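\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Ts}{\mathsf T}
\newcommand{\tf}{t_{\mathrm{fin}}}

\begin{document}
\title[Optimal exponents in the Boltzmann--Grad limit]{Optimal exponents in the long time derivation of the Boltzmann equation from short-range potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

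\begin{abstract}
We study Newtonian particles in $\Rb^d$, $d\ge2$, with a stable radial interaction of range $\eps$, in the Boltzmann--Grad limit. On every finite time interval where the Boltzmann solution $f$ keeps a Gaussian bound, we prove that the $s$-particle correlation function is within $\eps^{-\eta}(s\eps+s^2\eps^{d-1})$ of $f^{\otimes s}$ in $L^1$, for every $\eta>0$ and all $s$. Both terms in the parenthesis are necessary. This determines the exponents of the convergence rate and of the size of chaos. The potential need not be repulsive or monotone.
\end{abstract}
\maketitle

\section{Introduction}

The kinetic part of Hilbert's sixth problem asks for a derivation of the Boltzmann equation from Newton's laws for about $\eps^{1-d}$ particles of size $\eps$. For short times this was achieved by Lanford \cite{Lan} for hard spheres. Short-range potentials were treated by King \cite{King}, by Gallagher, Saint-Raymond and Texier \cite{GST}, and by Pulvirenti, Saffirio and Simonella \cite{PSS}. Pulvirenti and Simonella \cite{PS} asked how many particles are asymptotically independent, a number they call the size of chaos. For hard spheres and short times they showed that it is at least a power of $1/\eps$.

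Deng, Hani and Ma \cite{DHM} removed the restriction to short times for hard spheres. They obtain an error $\eps^\theta$, with a small $\theta>0$, for $s\le|\log\eps|$ particles. They remark that refinements of their proof would give $\theta=1-$ for $s=1$, and would allow $s\le\eps^{-\kappa}$ for a small $\kappa$ depending on the time.

For potentials there are two long time results. Deng, Jiang and Wu \cite{DJW} obtain the error $\eps^\theta$ for $s\le|\log\eps|$ and $d\ge2$. Their potentials are repulsive, satisfy $r\Phi''+2\Phi'\ge0$, and vanish to finite order at the edge of their support; the small exponent $\theta$ depends on that order. OpenAI \cite{OAI} treats stable potentials for $d=3$ and fixed $s$, without a rate.

In this paper we treat a class of potentials containing both of these, in every dimension, with the optimal exponents in $\eps$ and $s$.

\subsection{Setup and the main result}
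Write $z=(x,v)$ and $\mu=\eps^{1-d}$.

\begin{definition}[The dynamics and the ensemble]
The particles obey
\begin{equation}\label{newton}
\dot x_i=v_i,\qquad \dot v_i=-\eps^{-1}\sum_{j\ne i}\nabla\Phi\big((x_i-x_j)/\eps\big).
\end{equation}
Given a probability density $f_0$, the initial configuration $\xi_0$ is a Poisson process of intensity $\mu f_0$, conditioned on $|x_i-x_j|>\eps$ for $i\ne j$. It has $\Nc$ points and evolves into $\xi_t$. The correlation functions are defined by
\[
\int\phi\,f_s(t)=\mu^{-s}\,\Eb\sum_{i_1,\dots,i_s\text{ distinct}}\phi\big(z_{i_1}(t),\dots,z_{i_s}(t)\big).
\]
\end{definition}

If $Z=(z_1,\dots,z_s)$ respects the exclusion, then
\begin{equation}\label{void}
f_s(0,Z)=f_0^{\otimes s}(Z)\,\Pb\big(\xi_0\text{ has no point within distance $\eps$ of any }x_i\big).
\end{equation}
So the factorial moments satisfy $\mu^{-s}\Eb(\Nc)_s=\int f_s(t)\le1$, and consequently
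\begin{equation}\label{second}
\Eb\,(\Nc)_s^2=\sum_j\binom sj^2j!\,\Eb(\Nc)_{2s-j}\le\mu^{2s}(1+s/\mu)^s .
\end{equation}

\begin{definition}[The Boltzmann equation]
We consider mild solutions of
\begin{equation}\label{boltz}
(\partial_t+v\cdot\nabla_x)f=\int_{\Rb^d}\int_{\mathbb S^{d-1}}((v-v_*)\cdot\nu)_+\,(f'f_*'-ff_*)\,d\nu\,dv_*,\qquad f(0)=f_0 .
\end{equation}
Here $(v',v_*')$ are the incoming velocities of the two-body encounter that ends with velocities $(v,v_*)$ and relative position $\eps\nu$.
\end{definition}

\begin{assumption}\label{ass}
The potential $\Phi\not\equiv0$ is radial, continuous away from $0$, and zero for $|x|\ge1$. It is $C^2$ on $0<|x|<1$, with derivatives bounded near $|x|=1$. At the origin it is either $C^2$ or tends to $+\infty$. It is stable: for some $B\geq0$, $\sum_{i<j\le n}\Phi(x_i-x_j)\ge-Bn$ for all configurations.
\end{assumption}

As in \cite{DHM,DJW}, let $\|f\|_{\mathrm{Bol}^\beta}=\sum_{k\in\mathbb Z^d}\sup_{|x-k|\le\sqrt d,\,v}e^{\beta|v|^2}|f(x,v)|$.

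\begin{theorem}\label{main}
Let $d\ge2$, $\beta>0$, and let $\Phi$ satisfy Assumption \ref{ass}. Let $f\ge0$ solve \eqref{boltz} on $[0,\tf]$, with
\[
\sup_{t\le\tf}\|e^{2\beta|v|^2}f(t)\|_{L^\infty}<\infty,\qquad \|f_0\|_{\mathrm{Bol}^{2\beta}}+\|\nabla_xf_0\|_{\mathrm{Bol}^{2\beta}}<\infty .
\]
For every $\eta>0$ there is $\eps_0>0$ such that, for all $\eps\le\eps_0$, $t\in[0,\tf]$ and $s\ge1$,
\begin{equation}\label{maineq}
\|f_s(t)-f(t)^{\otimes s}\|_{L^1(\Rb^{2ds})}\le\eps^{-\eta}\big(s\eps+s^2\eps^{d-1}\big).
\end{equation}
\end{theorem}

\begin{proposition}\label{lower}
For small $\eps$, the left side of \eqref{maineq} is always at least $c\min(1,s\eps)$. For each $\Phi$ there are $f_0\in C_c^\infty$ and $t>0$ for which it is also at least $c\min(1,s^2\eps^{d-1})$. Here $c>0$ does not depend on $s$ or $\eps$.
\end{proposition}

\begin{remark}
Thus the error for fixed $s$ is $\eps^{1+o(1)}$. Chaos holds for $s=\eps^{-\alpha}$ if $\alpha<\min(1,\frac{d-1}2)$, and in general fails at this exponent. We do not remove the factor $\eps^{-\eta}$, and our $\eps_0$ is not explicit.
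\end{remark}

\subsection{Ideas of the proof}
We use the time layers and cumulants of \cite{DHM}, which build on the correlation errors of \cite{PS} and the dynamical cluster expansion of \cite{BGSS}. The closest argument to ours is that of \cite{OAI}. It already contains the following ingredients: an expansion over generations of whole interaction components on two time scales; centering of isolated particles only; one energy budget for all layers; and a gain from small subtrees kept hidden until their first contact. The initial estimate and the two scattering computations in Lemma \ref{scatter} also have counterparts there. We prove everything that we use. The additional ideas are these.

\begin{enumerate}
\item \textbf{Histories of polynomial size.} The histories in \cite{DHM,DJW,OAI} have $|\log\eps|^C$ particles, while we need $m\gg\mu^{1/2}$. A factor $m!$ is then unaffordable. Lemma \ref{search} multiplies the gains without summing over their order.
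\item \textbf{Crowding at all scales.} We measure the risk of an early recollision by the sum of $(\eps/|x_i-x_j|)^{d-1}$ over $j$, and control it by Liouville's theorem. A temporary speed limit makes this a local question.
\item \textbf{Two meshes.} The signed expansion does not depend on the fine time mesh. A mesh of size $\eps$ gives the sharp power of $\eps$, with a loss exponential in the number of particles passed between layers. A mesh of constant size gives arbitrarily fast exponential decay in that number. We use whichever bound is better.
\item \textbf{A sharp recollision bound.} Lemma \ref{bad} uses the collision times and one rotation. It needs no information on the cross-section.
\end{enumerate}

\subsection{Parameters and notations}\label{param}
We may assume $\beta\le1$ and $\eta<1$. Null sets are ignored throughout.

\emph{Normalization.} After a common dilation of $t$ and $x$, we assume that $\Phi$ does not vanish identically on any annulus $a<|x|<1$. The initial exclusion distance, including that in \eqref{void}, becomes $r_0\eps$ for a constant $r_0\ge1$.

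\emph{Layers.} We prove \eqref{maineq} at a time $t_*\in(0,\tf]$; at time $0$ the same proof works with no layers. The parameters $\delta,\tau_0,p,\eps$ are chosen in this order, after $\eta$. Put
\[
L=\lceil t_*/\tau_0\rceil,\qquad\tau=t_*/L,\qquad\sigma^2=\frac{\beta}{100\lceil\tf/\tau_0\rceil},\qquad V=|\log\eps| .
\]
The intervals $[(\ell-1)\tau,\ell\tau]$ are the \emph{layers}. Each is divided into equal \emph{steps} of length $h$. We use either the \emph{fine mesh} $h=\tau/\lceil\tau/\eps\rceil$ or the \emph{fixed mesh} $h=\tau/p$.

\emph{Constants.} Constants $C,C_0,A_1$ depend only on $d,\Phi,\beta,\tf,f$. Constants $C_\tau$ may also depend on $\tau_0$, but not on the mesh. Constants $C^*$ may depend on all parameters except $\eps$. With $C_0$ large enough for Sections \ref{sec.codes} and \ref{sec.conn}, we require
\begin{equation}\label{choice}
\gamma:=\frac{\eta}{4\log(2C_0)},\qquad\delta\le\min(\tfrac12,e^{-3/\gamma}),\qquad C_0^2\sqrt{\tau_0}\le\frac\delta{16}.
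\end{equation}

\emph{Speed limit.} Let $K(v)=\int_0^{|v|}\psi$, where $\psi$ is smooth, $\psi(r)=r$ for $r\le V$, $0<\psi'\le1$ and $\psi\le2V$. Then $|\nabla K|^2\le2K\le|v|^2$ and $K\ge|v|-1$. In Sections \ref{sec.diag}--\ref{sec.err} we replace $\dot x_i=v_i$ by $\dot x_i=\nabla K(v_i)$. This flow preserves Lebesgue measure (Lemma \ref{flow}) and the energy
\[
\Ec(Z)=\sum_i\big(K(v_i)+B+1\big)+\sum_{i<j}\Phi\big((x_i-x_j)/\eps\big)\ \ge\ \sum_i\big(1+K(v_i)\big).
\]

\emph{Spatial weight.} By Lemma \ref{envelope} there is an integrable $\rho:\Rb^d\to(0,1]$ with
\begin{equation}\label{rho}
\rho(x)\le e^{|x-y|}\rho(y),\qquad f+|\nabla_xf|\le C\rho(x)e^{-\beta|v|^2}\quad\text{on }[0,\tf].
\end{equation}

\section{Diagrams and the cumulant formula}\label{sec.diag}

\subsection{One step}
Two particles \emph{touch} if their distance is at most $\eps$, and are \emph{near} if it is at most $2r_0\eps$. The \emph{clumps} of a configuration are the components of its touching graph. A subset is \emph{closed} if it is a union of clumps. A particle is \emph{isolated} if it touches no other, and \emph{lonely} if it is near no other. Energy is additive over clumps.

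For a function $F$ of finite configurations, $\|F\|_n$ is its $L^1$ norm on $\Rb^{2dn}$. Let $\mathsf dZ$ be the measure equal to $\frac{\mu^n}{n!}dz_1\cdots dz_n$ on configurations of size $n$. Define $F(t)$ by
\[
\int\phi\,F(t)\,\mathsf dZ=\Eb\sum_{I\text{ closed in }\xi_t}\phi(I).
\]

\begin{definition}[Heaps]
Let a configuration evolve by itself for time $h$. Its \emph{clusters} are the components of the graph of pairs that touch at some time.

A \emph{heap} on $Y$ is an ordered partition of $Y$ into closed \emph{generations} $G_0,\dots,G_q$, each evolving by itself, together with a \emph{root set} $I\subseteq G_0$. Only $G_0$ may be empty. We require that $I$ is closed in $G_0$ at time $h$, that it meets every cluster of $G_0$, and that for $j\ge1$ every cluster of $G_j$ touches $G_{j-1}$ at some time. Each cluster outside $G_0$ contributes a sign $-1$. Define $\Ts_{h,k}$ by
\[
\int\phi\,\Ts_{h,k}F\,\mathsf dZ=\int F(Y)\sum_{\text{heaps on }Y,\ |Y\setminus I|=k}\pm\,\phi(I(h))\,\mathsf dY ,
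\]
and define $|\Ts_{h,k}|$ by dropping the signs.
\end{definition}

By Liouville's theorem, $\Ts_{h,k}F(Z)$ is an integral over the final states of $k$ further particles, with a factor $\mu^k/k!$ and a sum over their generations. There are at most $(k+1)^k$ choices of generations, so
\begin{equation}\label{crude}
\big\||\Ts_{h,k}|F\big\|_n\le(C\mu)^k\|F\|_{n+k}.
\end{equation}

\begin{lemma}\label{heap}
For every finite configuration $\xi$,
\[
\sum_{I\text{ closed in }\xi(h)}\phi(I)=\sum_{Y\text{ closed in }\xi}\ \sum_{\text{heaps on }Y}\pm\,\phi(I(h)).
\]
Moreover $\Ts_{h+h',k}=\sum_j\Ts_{h,j}\Ts_{h',k-j}$.
\end{lemma}

\begin{proof}
Classify $I$ by the union $G_0$ of the clusters of $\xi$ that it meets. A closed set $G_0$ is a union of clusters of $\xi$ exactly when no cluster of $\xi\setminus G_0$ touches it, the two sets evolving separately. Expand this indicator by inclusion--exclusion. The result is a signed sum over closed $G_1\subseteq\xi\setminus G_0$ all of whose clusters touch $G_0$, subject to $G_1$ being a union of clusters of $\xi\setminus G_0$. Expand the last condition in the same way, and continue until an empty generation occurs. This proves the identity.

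Apply the identity once for time $h+h'$, and also for $h$ and $h'$ in succession. The map $\phi\mapsto(\xi\mapsto\sum_{Y\text{ closed in }\xi}\phi(Y))$ is injective, by induction on $|\xi|$. This gives the second claim.
\end{proof}

\subsection{Cumulants}
For a function $g$ of one particle, let
\[
(g*F)(Z)=\sum_D F(Z\setminus D)\prod_{z\in D}g(z),
\]
where $D$ runs over the sets of isolated particles of $Z$. Then $g*(g'*F)=(g+g')*F$. Let $\mathbf e$ be the indicator of the empty configuration, and define
\[
g_0=f_0,\qquad g_\ell(z)=\sum_k\Ts_{\tau,k}(g_{\ell-1}*\mathbf e)(z),\qquad E_\ell=(-g_\ell)*F(\ell\tau).
\]
The series converges by Proposition \ref{propg} below.

\begin{lemma}\label{init}
$E_0(Z)=0$ unless all particles of $Z$ are isolated. If $Z$ has $n$ particles, $q$ of them lonely, then $|E_0(Z)|\le C^n\eps^qf_0^{\otimes n}(Z)$.
\end{lemma}

\begin{proof}
The first claim follows from the exclusion. For the second use \eqref{void}. A lonely particle does not affect the exclusion inside $Z$. Summing over whether it lies in $D$ therefore gives minus the indicator that $\xi_0$ meets its ball. These $q$ balls are disjoint. Since $f_q(0)\le f_0^{\otimes q}$, all are met with probability at most $(C\mu\eps^d)^q$.
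\end{proof}

Formally, $E_\ell=(-g_\ell)*\sum_k\Ts_{\tau,k}(g_{\ell-1}*E_{\ell-1})$. We substitute the series for $g_\ell$, split each $\Ts_{\tau,k}$ into steps, and iterate. The terms are the following objects.

\begin{definition}[Diagrams]
A \emph{diagram} is read downward, from its top time to time $0$. The time elapsed in this direction is called \emph{depth}. Its $n$ \emph{roots} enter the top layer, which may consist of fewer steps than a complete layer. Each layer is built as follows.
\begin{enumerate}
\item Some isolated entering particles are declared \emph{private}. Each receives its own colour and a sign $-1$. The others have the \emph{main} colour.
\item In each step, the particles of each colour form the root set of a heap. The other particles of this heap are \emph{born} at the top of the step and receive that colour.
\item At the bottom, some main particles are declared \emph{survivors} and enter the next layer. Every other particle must be isolated within its colour. It \emph{dies}, and in layer $\ell$ contributes a factor $g_{\ell-1}$.
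\end{enumerate}
The survivors at time $0$ must be isolated, and contribute $E_0$. The declarations in (1) and (3) are the \emph{flags}.

Consider the graph of pairs, of any colours, that touch during a layer. The layer is \emph{reduced} if every component with exactly one entering particle contains a survivor. We require all layers below the top one to be reduced. An \emph{$E$-diagram} has a complete and reduced top layer. An \emph{$F$-diagram} has no private particle in its top layer. An \emph{open} diagram is defined like an $F$-diagram, except that the root set of the first heap need not be closed in $G_0$.

We write $m$ for the number of particles, and $S$ for the sum over the layers of the numbers of survivors. Thus $S\le Lm$. Diagrams are integrated over the birth states with the factor $\mu^{m-n}/(m-n)!$, and summed over all discrete choices. The signed sums, as functions of the roots, are $\Dc^F_m$ and $\Dc^E_m=\sum_S\Dc^E_{m,S}$.
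\end{definition}

\begin{lemma}\label{cancel}
Fix the numbers of births and of survivors in a complete layer. The terms that are not reduced cancel. Consequently $\Dc^E_{m,S}$ does not depend on the mesh.
\end{lemma}

\begin{proof}
Take the first component with one entering particle and no survivor, and switch it between main and private. It never touches the other particles. So all trajectories, generations and constraints are unchanged, while the sign is reversed. This is an involution. The unrestricted sum over the layer does not depend on the mesh, by Lemma \ref{heap}.
\end{proof}

\begin{definition}[Weight]
The energy $\Ec$ of a diagram is the sum of the energies of its particles at death or at time $0$. By conservation it is also the total energy of the clumps at the top and at birth. The \emph{weight} of a set of diagrams is the integral over that set, roots included, of
\begin{equation}\label{weight}
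A_1^m\,\eps^{q}\,e^{-\beta\Ec/2}\prod_{\text{roots}}\rho(x_i),
\end{equation}
where $q$ is the number of lonely particles among the survivors at time $0$.
\end{definition}

\section{Statements of the main estimates}

\begin{proposition}\label{propg}
For $\ell\le L$ we have $|g_\ell-f(\ell\tau)|\le\eps V^C\rho\,e^{-\beta\Ec}$.
\end{proposition}

The total distance travelled by the roots is at most $\tf\sqrt{2n\Ec}\le\sigma^2\Ec+C_\tau n$. Hence, by Proposition \ref{propg}, Lemma \ref{init} and \eqref{rho}, the integrand of a diagram is at most $C_\tau^n$ times \eqref{weight}, if $A_1$ is large.

Call a diagram \emph{connected} if the graph of pairs that are ever near is connected.

\begin{proposition}\label{propconn}
With the fine mesh, the connected $E$-diagrams with given $(n,m,S)$ have weight at most $C_0^S4^{-m}\omega_n$, where
\[
\omega_1=\eps V^C,\qquad\omega_n=n!\,(V^C/\mu)^{n-1}\quad(n\ge2).
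\]
\end{proposition}

\begin{proposition}\label{propmaster}
There is $p$ such that, with the fixed mesh and for $m\le\mu^{2/3}$, the diagrams (open or not) with given $(n,m,S)$ have weight at most $(C^*)^n\delta^S2^{-m}$.
\end{proposition}

\begin{proposition}\label{properr}
There is $M\in[\mu^{3/5},\mu^{2/3}]$ such that
\[
\Big\|E_L-\sum_{m\le M}\Dc^E_m\Big\|_n\le(C^*)^n2^{-M}\qquad(1\le n\le M).
\]
The probability that some $|v_i|$ reaches $V$ before time $t_*$ is at most $\eps^4$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} assuming Propositions \ref{propg}--\ref{properr}]
The left side of \eqref{maineq} is at most $2$, so we may assume $s\eps+s^2/\mu\le2\eps^\eta$. By Proposition \ref{properr}, \eqref{second} and Cauchy--Schwarz, the speed limit changes $f_s$ by $O(\eps^2)$ in $L^1$. The modified $f_s$ dominates $F(t_*)$ and has mass at most $1=\int f^{\otimes s}$. Its distance from $f^{\otimes s}$ is therefore at most $2\|F(t_*)-f^{\otimes s}\|_s$. Since $F(t_*)=g_L*E_L$, Proposition \ref{propg} gives
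\[
\|F(t_*)-f^{\otimes s}\|_s\le s\eps V^C+Cs^2\eps^d+C\sum_{n=1}^s\frac{s^n}{n!}\|E_L\|_n .
\]
Replacing $E_L$ by $\sum_{m\le M}\sum_S\Dc^E_{m,S}$ costs at most $e^{C^*s}2^{-M}\le\eps^2$.

For $S>\gamma nV$ use the fixed mesh. By Proposition \ref{propmaster} and \eqref{choice}, these terms contribute at most $\sum_{n\ge1}(C^*s\eps^3)^n\le s\eps^2$.

For $S\le\gamma nV$ use the fine mesh, and the inequality $1\le\eps^{-\eta n/4}(2C_0)^{-S}$. Each connected component of an $E$-diagram is an $E$-diagram with at least one root, and \eqref{weight} is multiplicative. Put $y=C_\tau s\eps^{-\eta/4}$. By the exponential formula and Proposition \ref{propconn}, these terms contribute at most
\[
\exp\Big(C\sum_{n\ge1}\frac{y^n\omega_n}{n!}\Big)-1\le V^C\big(y\eps+y^2/\mu\big).
\]
This proves \eqref{maineq}.
\end{proof}

\section{Preparations for the estimates}\label{sec.codes}

In Sections \ref{sec.codes}--\ref{sec.exp}, $t$ denotes depth, and velocities are reversed accordingly.

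\subsection{Codes}
Fix a step and a colour, and call the root set of its heap \emph{old}. We begin with the following \emph{blocks}: the old set, and the newborn clumps of each generation. We record three types of edges.
\begin{enumerate}
\item Each newborn clump is spanned by a tree of \emph{initial} edges. In an open diagram, newborn particles in the clump of a root are tied to the old block by initial edges.
\item When two blocks of the same generation first touch, we record a \emph{real} edge between the touching particles and merge the blocks.
\item The final blocks are $G_0$ and the clusters of the other generations. For each such cluster we record a \emph{virtual} edge at the last depth at which it touches the preceding generation. The distance is then exactly $\eps$, since the generations are separated at the bottom of the step.
\end{enumerate}
Together the edges form a forest, which we orient towards the roots. So each non-root particle $i$ has a \emph{parent} $a_i$. An initial edge has the parameter $y_i=(x_i-x_{a_i})/\eps$ in the unit ball. A real or virtual edge has the parameter $(t_i,\nu_i)$, where $x_i(t_i)-x_{a_i}(t_i)=\eps\nu_i$. The \emph{code} consists of the flags, the root states, and the parent, type, parameter and birth velocity $v_i$ of every other particle.

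The code determines the diagram. In each step, let each block evolve by itself. At each real edge, in order of depth, fix the relative translation of two blocks and merge them. Then place the remaining blocks using the virtual edges. This procedure makes sense whether or not the result satisfies the constraints of a diagram.

The relative translations depend on the parameters in a triangular way. By the area formula we may bound $\mu^{m-n}\prod dx_i$ by the product of
\begin{equation}\label{jac}
\eps\,dy_i\qquad\text{or}\qquad J_i\,dt_i\,d\nu_i,\quad J_i=|(\dot x_i-\dot x_{a_i})(t_i)\cdot\nu_i| .
\end{equation}

A particle of generation $0$ \emph{appears} when its block joins the old block. A cluster of a higher generation appears at the depth of its virtual edge, or when its parent appears if that is later. Roots appear at depth $0$.

A non-root particle $i$ is \emph{simple} if its edge is not initial, its parent is old, and it has no child born in the same step. It then appears at $t_i$, and we speak of the \emph{birth} $i$ at depth $t_i$. The other non-root particles are \emph{exceptional}. Up to depth $t$, the trajectories of particles that have appeared do not depend on the code entries of simple births later than $t$.

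\subsection{The summation bound}

\begin{lemma}\label{sum}
For either mesh, and allowing open diagrams, the following hold.
\begin{enumerate}
\item The diagrams with given $(n,m,S)$ have weight at most $C_\tau^nC_0^S(C_0\sqrt{\tau_0})^m$. This remains true with $\beta/4$ in place of $\beta/2$ in \eqref{weight}.
\item If each $J_i$ is replaced by $J_i^2$, the bound is $C_\tau^m$.
\item For one layer, fixed roots and $b\in[\beta/2,2\beta]$, the integral of $A_1^me^{-b\Ec}$ is at most
\[
C^n(C_0\sqrt{\tau_0})^{m-n}\prod_{\text{roots}}e^{-(b-4\sigma^2)K(v_i)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix the roots, the birth velocities, the initial edges with their parameters, and the flags. The flags have at most $4^{m+S}$ choices. The energies of all newborn clumps are now fixed. Put $w(X)=|X|+\sigma^2\Ec(X)$. This is additive and conserved, and for two blocks
\begin{equation}\label{ww}
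\sum_{i\in X,\,j\in X'}|\dot x_i-\dot x_j|^a\le C\sigma^{-a}w(X)w(X')\qquad(a=1,2).
\end{equation}

Consider a layer with $n_\ell$ entering and $k_\ell$ newborn particles. Regard the entering set as one vertex, of weight $n_\ell+\sigma^2\Ec$, and each newborn clump as a vertex of weight $w$. Particles tied to roots by initial edges are included in the first vertex. The total weight is at most $W_\ell:=n_\ell+k_\ell+2\sigma^2\Ec$.

Fix the depths and types of the remaining edges, and the pairs of blocks that they join, counting the old blocks of all colours as one. Sum over their endpoints and integrate their directions, starting with the last step. Within a step treat the virtual edges first, and then the real edges from last to first. The factors $J_i$ not yet treated do not depend on the edge being treated. So each edge contributes the right side of \eqref{ww}.

Expand the block weights into vertex weights. We obtain at most a sum over the trees on the vertices, with a factor $C\tau_0\sigma^{-a}ww'$ for an edge joining vertices of weights $w,w'$. By Cayley's formula, on $k+1$ vertices,
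\[
\sum_{\text{trees}}\prod_{\text{edges}}ww'=\Big(\prod w\Big)\Big(\sum w\Big)^{k-1}\le W_\ell^ke^{W_\ell}.
\]
If the layer has $j$ initial edges, then $k=k_\ell-j$. Their choices and parameters contribute at most $2^{n_\ell+k_\ell}(C\eps(n_\ell+k_\ell))^j$, and
\[
(n_\ell+k_\ell)^jW_\ell^{k_\ell-j}e^{W_\ell}/k_\ell!\le e^{2W_\ell}.
\]
Now $2\sum W_\ell\le2m+2S+4L\sigma^2\Ec$, and $4L\sigma^2\le\beta/25$. What remains of the exponential weight integrates the velocities, and $\rho$ integrates the root positions. There are at most $2^{m+L}$ sequences $(k_\ell)$. Since $\tau_0/\sigma\le C\sqrt{\tau_0}$ and $\tau_0/\sigma^2\le C$, all three claims follow.
\end{proof}

\section{Proof of Propositions \ref{propg} and \ref{propconn}}\label{sec.conn}

In this section we use the fine mesh, so $h\le\eps$.

\subsection{Trees}
Suppose that $n=1$, that all other particles are simple, and that $\Ec\le V^2/4$. The speed limit is then inactive. Order the births by depth, and call the list $(a_k,t_k,\nu_k,v_k)$ a \emph{tree}.

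Its \emph{ideal} trajectories $x_k^0$ are those of the Duhamel expansion of \eqref{boltz}. Particle $k$ follows its parent until $t_k$, and is then given the velocity $v_k$. Let $u_k$ be its velocity relative to the parent. If $u_k\cdot\nu_k<0$ (a real birth), the two velocities are instantly scattered. Otherwise (a virtual birth) they are unchanged. All trajectories are continued to the bottom of the diagram. The \emph{ideal measure} is $\prod|u_k\cdot\nu_k|\,dt_k\,d\nu_k\,dv_k$.

Let $\theta_k$ be the duration of the two-body encounter $(u_k,\nu_k)$, with $\theta_k=0$ for a virtual birth. Put $\Delta=C_1V\sum_k(\eps+\theta_k)$, with $C_1$ a large constant. If $\Pi$ is the set of births on the path in the tree between two points at depth $t$, then
\begin{equation}\label{path}
x_i^0(t)-x_j^0(t)=\sum_{k\in\Pi}(t-t_k)\zeta_k .
\end{equation}
Each $\zeta_k$ is one of boundedly many rotation-equivariant functions of $(u_k,\nu_k)$. For the first birth $k_0\in\Pi$ we have $|\zeta_{k_0}|=|u_{k_0}|$.

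\begin{definition}
A tree is \emph{good} if \eqref{path} has length greater than $\Delta$ whenever $|\Pi|\ge2$, and $|u_k|\,|t_k-t'|>\Delta$ for every birth $k$ and layer boundary $t'$. Otherwise it is \emph{bad}.
\end{definition}

An encounter displaces its particles from the ideal trajectories by at most $CV(\eps+\theta_k)$. Before $t_k$, particle $k$ is within $CV\eps$ of its parent. By induction on depth, the true trajectories of a good tree stay within $\Delta/4$ of the ideal ones. Particles touch only in the encounter of a parent with its child, and no two are near at a layer boundary. So a good tree with its flags codes exactly one diagram, and for such diagrams the ideal measure is exact.

\begin{lemma}\label{bad}
Let $n=1$. The bounds of Lemma \ref{sum}(1) and (3), the latter with $5\sigma^2$ in place of $4\sigma^2$, gain a factor $C_\tau m^CV^C\eps$ in each of these cases:
\begin{enumerate}
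\item we keep only the diagrams that are not coded by good trees;
\item we use the ideal measure, and either keep only bad trees or insert the factor $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Proof part 1.} The region $\Ec>V^2/4$ gains $e^{-\sigma^2V^2/4}$. A diagram with an exceptional particle has an initial edge, or two edges whose depths differ by at most $\eps$. In the proof of Lemma \ref{sum}, either gains $C_\tau m^2\eps$. It remains to consider trees.

For a bad tree, let $j$ be the first birth such that the tree ending with $j$ is bad. Sum over the later edges as in Lemma \ref{sum}. The factors $J_k$ with $k<j$ are the ideal ones. So is $J_j$, unless $0<t_j-t_k\le\theta_k$ for some $k$; in that case sum over edge $j$ as well. Given the order of the births and their layers, the ideal factors do not depend on the depths. We therefore integrate the depths next.

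\textbf{Proof part 2.} The depths range over a product of simplices. If $\tau<\tau_0/2$ there is only one layer, and we enlarge its simplex to size $\tau_0$. The domain is convex and contains a ball of radius $\tau_0/(Cm)$. The volume of a convex body in $\Rb^k$ is at least the area of any section, times the width in the normal direction, divided by $k$. So a slab of width $y$ occupies a fraction at most $C_\tau m^2y$ of the domain.

The condition $0<t_j-t_k\le\theta_k$ defines a slab of width $\theta_k$. A violation at a layer boundary defines one of width $2\Delta/|u_k|$.

Suppose that \eqref{path} has length at most $\Delta$, for one of the at most $Cm^2$ paths with $|\Pi|\ge2$. Let $k_1\in\Pi\setminus\{k_0\}$ maximize $|\zeta_k|$. If $|\zeta_{k_1}|\le|u_{k_0}|/(2m)$, then \eqref{path} has length at least $(t-t_{k_0})|u_{k_0}|/2$. Hence $t_{k_1}-t_{k_0}\le2\Delta/|u_{k_0}|$.

Otherwise let $\alpha$ be the sine of the angle between $\zeta_{k_0}$ and $\zeta_{k_1}$. There is a unit vector $e$, orthogonal to $\sum_\Pi\zeta_k$, such that $|e\cdot\zeta_k|\ge\alpha|u_{k_0}|/(Cm)$ for $k=k_0$ or $k=k_1$. We have $|\sum_\Pi t_k\,e\cdot\zeta_k|\le\Delta$, which again defines a slab. In both cases the fraction of depths is at most
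\begin{equation}\label{frac}
C_\tau m^C\sum_k\min\Big(1,\frac{V(\eps+\theta_k)}{\alpha|u_{k_0}|}\Big).
\end{equation}

\textbf{Proof part 3.} Each term obtained depends on the variables $(u,\nu)$ of at most three births. At these births use $u$ in place of $v$ as the variable, and fix the parent and the integer part of $|v|^2$. This costs $m^CV^C$, and fixes all weights $w$ up to constants. Sum over the other births from last to first. By \eqref{ww}, birth $k$ in layer $\ell$ gives at most $C\sigma^{-1}w_kW_\ell$. With the simplex volumes $\tau_0^{k_\ell}/k_\ell!$, this reproduces the bounds of Lemma \ref{sum}.

It remains to integrate \eqref{frac} against $|u\cdot\nu|\,du\,d\nu$ on $|u|\le2V$, at the chosen births. Rotating $(u_{k_1},\nu_{k_1})$ changes only $\alpha$. For $y\ge\eps/2$, the average of $\min(1,y/\alpha)$ is at most $CVy$. By Lemma \ref{scatter}(1), the integral of $(\eps+\theta_k)/|u_{k_0}|$ is at most $\eps V^C$, also when $k=k_0$. The other slabs, and the factor $\Delta$, are treated in the same way without the rotation.
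\end{proof}

\begin{proof}[Proof of Proposition \ref{propg}]
Let $\beta_\ell=2\beta-10\ell\sigma^2\ge\beta$. We show by induction that
\[
|g_\ell-f(\ell\tau)|\le C_\tau^\ell\,\eps V^C\rho\,e^{-\beta_\ell\Ec}.
\]
For small $\eps$ this implies $|g_\ell|\le A_1\rho\,e^{-\beta_\ell\Ec}$.

By Lemma \ref{sum}(3), the series for $g_\ell$ converges geometrically. We keep the factor $\rho$ of the root only. Moving it to the top of the layer costs $C_\tau e^{\sigma^2\Ec}$. Replace the factors $g_{\ell-1}$ by $f((\ell-1)\tau)$ one at a time. The induction hypothesis bounds the error.

By Lemma \ref{bad}(1) we may then restrict to good trees. On these we replace the true positions by the ideal ones, at the cost of a factor $Cm\Delta$ by \eqref{rho}. This is admissible by Lemma \ref{bad}(2), which also allows us to restore the bad ideal trees. Ideal trees of energy above $V^2/4$ are negligible as before.

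The result is the Duhamel series of \eqref{boltz} on the layer. Its remainder tends to zero, by \eqref{rho} and the same summation bound. So it equals $f(\ell\tau)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propconn}]
Let $n=1$. In a good tree, each component of the touching graph of a layer has exactly one entering particle. If all layers are reduced, there is therefore a survivor at time $0$. It is lonely, so \eqref{weight} contains a factor $\eps$. The other diagrams are covered by Lemma \ref{bad}.

Let $n\ge2$. Start each root in its own block, and record an \emph{extra} edge whenever two main blocks descending from different roots first touch. The resulting groups of roots, with their descendants, do not interact and can be translated independently. Join them by further extra edges, each at the first depth at which a particular pair is near.

There are $n-1$ extra edges, and their parameters replace the relative positions of the roots. Each has total measure at most $C(\eps^d+V\eps^{d-1})\le CV/\mu$, including the Jacobian. Their endpoints have at most $m^{2(n-1)}/(n-1)!\le C^n2^mn!$ choices. With these data fixed, the proof of Lemma \ref{sum} applies unchanged, since it uses only the total weight $w$ of the old particles. One factor $\rho$ integrates the remaining translation. Now use \eqref{choice}.
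\end{proof}

\section{The exposure argument: proof of Proposition \ref{propmaster}}\label{sec.exp}

\subsection{Adaptive searches}
Let $X_1,\dots,X_q$ be independent, with laws $P_j$. A \emph{search} assigns to each undiscovered $X_j$ an increasing right-continuous family of sets $\Omega_j(t)$, determined by the values discovered strictly before $t$. The value $X_j$ is discovered at the first time $T_j$ with $X_j\in\Omega_j(T_j)$.

\begin{lemma}\label{search}
The probability that every $X_j$ is discovered, with $P_j(\Omega_j(T_j))\le b_j$, is at most $\prod b_j$.
\end{lemma}

\begin{proof}
We prove this for finite measures, by induction on $q$. Until the first discovery the sets are deterministic. Put $c_j(t)=(b_j-P_j(\Omega_j(t)))_+$ for these sets.

Fix the first discovery time $t$, the least index $j$ discovered then, and the value $X_j$. The other variables lie outside $\Omega_l(t)$ for $l<j$, and outside $\Omega_l(t-)$ for $l>j$. Apply the induction hypothesis to their measures restricted to these complements. The total is at most
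\[
\sum_j\int\prod_{l<j}c_l(t)\prod_{l>j}c_l(t-)\,(-dc_j(t)).
\]
This is the total decrease of $\prod c_j$, so it is at most $\prod b_j$.
\end{proof}

\subsection{Negligible diagrams}
If $S\le m$, Proposition \ref{propmaster} follows from Lemma \ref{sum} and \eqref{choice}. If $n\ge m/(4L)$, or if $m$ is bounded, it follows by enlarging $C^*$. We therefore assume
\[
S>m,\qquad n<m/(4L),\qquad m_0\le m\le\mu^{2/3},
\]
with $m_0$ a large constant. In particular $L\ge2$ and $\tau\ge\tau_0/2$. Given $\delta_1>0$, call a set of diagrams \emph{negligible} if its weight is at most $(C_\tau\sqrt{\delta_1})^m$. It suffices to show that, for any $\delta_1$, all our diagrams together are negligible when $p$ is large.

Define a probability $\mathbf P$ on codes by choosing all entries independently. Root positions have density proportional to $\rho$, and velocities to $e^{-\beta K/2}$. Parents are uniform in $\{1,\dots,m\}$. An edge is initial with probability $\eps$, and otherwise is equally likely to be real or virtual. Parameters and flags are uniform, with depths in $[0,\tf]$. Since $m^{m-n}/(m-n)!\le e^m$, Cauchy--Schwarz and Lemma \ref{sum}(2) give
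\begin{equation}\label{CS}
\mathrm{weight}(\mathcal B)\le C_\tau^m\,\mathbf P(\text{codes of }\mathcal B)^{1/2}.
\end{equation}

Put $\kappa=1/(20L)$. Depending on $\delta_1$, choose $R_0,\lambda$ large and $\kappa_1$ small. Then choose $R$ large, put $\kappa_2=\min(\kappa/\lambda,\kappa_1/(200d))$, and choose $p$ large. For a vector $y$ in space or space-time, let
\[
\chi(y)=\min\big(1,(\eps/|y|)^{d-1}\big),\qquad\text{and put}\quad\vartheta=\eps^{1/12}.
\]
A main particle $a$ that has appeared is \emph{crowded} at depth $t$ if $|v_a|>R$ or $\sum_{i\ne a}\chi(x_i-x_a)>\vartheta$. The sum is over the main particles that have appeared before $t$. A simple main birth $j$ is crowded if $a_j$ is crowded at $t_j$.

The simple births form a binary forest. The two successors of $j$ are the next simple birth with parent $a_j$, and the first with parent $j$. The \emph{subtree} of $j$ consists of $j$ and its iterated successors.

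\begin{lemma}\label{negl}
Outside a negligible set, the following hold.
\begin{enumerate}
\item $\Ec\le R_0m$, and at most $m/(4L)$ survivors at time $0$ are lonely.
\item At most $\kappa m$ simple births have a subtree of size greater than $\lambda$.
\item At most $\kappa_2m$ particles are exceptional or have $t_i$ within $h^2$ of the bottom of a step.
\item At every depth, at most $\kappa_1m$ particles are crowded.
\item At most $\kappa m$ births are crowded.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Proof of (1).} Use Lemma \ref{sum}(1), with the spare factor $e^{-\beta\Ec/4}$ and the factor $\eps^q$ in \eqref{weight}.

\textbf{Proof of (2).} Fix the set of $k$ simple particles, in at most $2^m$ ways, and their depths. Their parents determine, and are determined by, a list of at most $m$ binary trees with an increasing labelling. There are at most $8^m$ shapes. By the hook length formula for forests \cite{Knuth}, the number of increasing labellings is $k!$ divided by the product of the subtree sizes. Each has probability $m^{-k}$. So failure has probability at most $16^m\lambda^{-\kappa m}$, and \eqref{CS} applies.

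\textbf{Proof of (3).} At least half of the exceptional particles have either an initial edge, or a depth within $h$ of the depth of the nearest non-initial edge above them (or of $0$). Revealing parameters from the roots downward, each such event has conditional probability at most $Ch$. The same bound holds for lying within $h^2$ of the bottom of a step. Failure has probability at most $2^m(Ch)^{\kappa_2m/2}$.

\textbf{Proof of (4).} Assume (1) and (3), and suppose that (4) fails. At most $\kappa_1m/2$ particles have $|v|>R$. Let $\chi_0$ be $\chi$ restricted to $|y|\le\eps^{1/6}$. Since $m\le\mu^{2/3}$, replacing $\chi$ by $\chi_0$ changes each sum by at most $\eps^{1/6}$. Over a time $\eps/V$, the function $\chi(x_i-x_a)$ changes by a bounded factor. So at some depth $t$ in a fixed grid of $C^*V/\eps$ points, at least $\kappa_1m/2$ main particles satisfy $\sum_i\chi_0(x_i-x_a)\ge\vartheta/C$. Here we sum over all other main particles alive at $t$.

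Split these main particles into two sets so as to maximize the total $\chi_0$ across the split. Each particle then has at least half of its sum on the other side. Hence the indicator of failure at $t$ is at most
\begin{equation}\label{soft}
\sum_{|\mathcal A|=\lceil\kappa_1m/4\rceil}\ \prod_{a\in\mathcal A}\ \sum_{i\notin\mathcal A}C\vartheta^{-1}\chi_0(x_i-x_a).
\end{equation}
Expand the product, and call the pairs $(a,i)$ in a term \emph{soft edges}. They form disjoint stars. The integral of each factor over $x_a$ is at most $C\eps^{1/12}/\mu$.

Integrate out the particles born in private colours by Lemma \ref{sum}(3). Let $m'$ particles remain, and follow each only while it is main. Fix their flags, birth steps and generations. A simple particle has generation $0$ or $1$, so by (3) there are at most $(C^*)^mm^{\kappa_2m}$ choices. These data specify which particles evolve together in each step.

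By Liouville's theorem, we may now use as the variable for each particle its state at the depth of its life closest to $t$. The kinetic energies of these states add up to at most $\Ec$, so their velocities can be integrated.

Take the stars and the remaining single particles as blocks. Sweep from $t$ to the bottom, and then from $t$ to the top. Whenever two blocks touch, record an edge and merge them. Until then, the explored trajectories of each block depend only on its own variables, and move rigidly under translation. As in \eqref{jac}, each recorded edge therefore costs at most $C(\eps^d+V\eps^{d-1})\le CV/\mu$. The first term accounts for a contact at the first moment of a sweep when both particles exist.

We end with $c\le n$ blocks, each containing a root. The factors $\rho$ integrate their translations. The soft and recorded edges form one of at most $2^{m'}(m')^{m'-c}$ forests, and
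\[
\frac{\mu^{m'-n}}{(m'-n)!}\Big(\frac{m'}\mu\Big)^{m'-c}\le e^{m'} .
\]
So failure has weight at most $\eps^{-1}(C^*V)^{m+1}m^{\kappa_2m}\eps^{\kappa_1m/48}$. Since $m^{\kappa_2}\le\eps^{-\kappa_1/200}$, this is negligible for large $m_0$ and small $\eps$.

\textbf{Proof of (5).} Fix the set of simple particles, and all entries except their parents. Reveal these parents in order of depth. The set of crowded particles at $t_j$ is known before $a_j$ is revealed. So the probability that (4) holds and (5) fails is at most $4^m\kappa_1^{\kappa m}$.
\end{proof}

\subsection{Selecting branches}
Consider a diagram satisfying (1)--(5).

The \emph{family} of a particle entering a layer consists of that particle and those attached to it through edges of that layer. In a reduced layer, a family without survivors touches another family. Call a survivor \emph{marked} if its family in the next layer has no survivor, or if it is at time $0$ and is not lonely.

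Since $S>m$, some layer has at least $m/L$ survivors. From each, follow surviving members of families downward. We reach distinct particles, each marked or lonely at time $0$. So at least $10\kappa m$ non-root particles are marked. They were all born in the main colour.

We also need to control particles that appear just after a birth. Let $\mathcal U$ be the set of simple main births that are not crowded. Let $Y_i$ be the space-time point where a non-root main particle $i$ appears, and let $\mathcal U_i$ consist of the earlier births of $\mathcal U$ in the same step. We claim
\begin{equation}\label{late}
\sum_{j\in\mathcal U_i}\chi(Y_j-Y_i)\le CV^d\vartheta ,
\end{equation}
provided that, when $i\notin\mathcal U$, we omit the $j$ with $Y_j$ closest to $Y_i$.

If $i\in\mathcal U$, then at depth $t_i$ particle $j$ is within $CV(\eps+|Y_j-Y_i|)$ of $a_i$. Also $j\ne a_i$, because $a_i$ is old. As $i$ is not crowded, \eqref{late} follows. For general $i$, let $n_r$ be the number of $j\in\mathcal U_i$ with $|Y_j-Y_i|\le r$, for $r\ge\eps$. The same reasoning applied to the last of them gives $n_r-1\le\vartheta(CVr/\eps)^{d-1}$. Sum over dyadic $r\in[\eps,1]$. Larger distances contribute at most $m/\mu\le\vartheta$. This proves \eqref{late}.

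At most $2\kappa m$ births are omitted. Sum \eqref{late} over $i$ and apply Markov's inequality. All but $3\kappa m$ of the births $j\in\mathcal U$ then satisfy
\begin{equation}\label{late2}
\sum_{i:\ j\in\mathcal U_i}\chi(Y_j-Y_i)\le\vartheta^{1/2}.
\end{equation}

The \emph{region} of a simple birth $j$ consists of the trajectories of the particles born in its subtree, and that of $a_j$ after $t_j$. Call $j$ \emph{spoiled} if an exceptional particle is attached to its region. One exceptional particle spoils at most $\lambda$ births whose subtrees have size at most $\lambda$.

By (2), (3) and (5), at least $3\kappa m$ marked particles $j$ have all of the following properties. They lie in $\mathcal U$, satisfy \eqref{late2}, are not spoiled, have subtrees of size at most $\lambda$, and have $t_j$ at least $h^2$ above the bottom of the step. Subtrees are nested or disjoint. Taking the minimal ones, we obtain at least $3\kappa m/\lambda$ such births with disjoint subtrees.

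The \emph{branch} of such a birth $j$ is its region if $j$ is real. If $j$ is virtual, it consists only of particle $j$ and its descendants. The births in the branch other than $j$ are \emph{inner}. The \emph{hidden variable} $X_j$ consists of $(v_j,\nu_j)$ and the entries $(t_k,\nu_k,v_k)$ of the inner births. Together with the other entries of the code and the state of $a_j$ at $t_j$, it determines the \emph{free evolution} of the branch. In this evolution all outside particles are absent and no particle dies.

\subsection{One branch}
Fix $\delta_2>0$, a state of $a_j$ with $|v_{a_j}|\le R$, and the parents and types in the branch. We consider only values of $X_j$ consistent with these data.

\begin{lemma}\label{branch}
Outside a set of \emph{irregular} values of $X_j$, of probability at most $\delta_2$, the free evolution has the following properties for small $\eps$.
\begin{enumerate}
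\item Speeds are at most $C^*$. After $t_j$, two particles are near only if they are parent and child, in the layer of the child's birth and not at a layer boundary.
\item For any fixed $2V$-Lipschitz path and any $t_0\ge\eps$, the regular values for which the branch is near the path at some depth $t\ge t_j+t_0$ have probability at most $C^*V(\eps/t_0)^{d-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the relative variables $(t_k-t_j,u_k,\nu_k)$ of the ideal tree. Their laws have bounded densities and are tight, uniformly in the state of $a_j$.

Continue each ideal particle upward from its birth, with its birth velocity. The difference of two of the resulting lines has the form \eqref{path}. If at least two $\zeta_k$ are nonzero, then almost surely two are not parallel, by rotation invariance. The lines then do not meet, for almost all differences of depths. So almost surely the ideal particles meet only at the births, as parent and child. Almost surely all encounters are finite, by Lemma \ref{scatter}.

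Discard a set of small probability so that these statements hold with uniform margins. We may also arrange that velocities, $1/|u_k|$ and $\theta_k/\eps$ are bounded, and that inner births stay a fixed distance from layer boundaries. The free evolution is then within $C^*\eps$ of the ideal one, and (1) follows.

By Lemma \ref{scatter}(2), we may further arrange that each velocity $v^+$ with which a branch particle leaves the birth $j$ has density at most $C^*$. For a virtual birth, $v^+=v_j$. By Galilean invariance, every ideal particle of the branch has position $x_{a_j}(t_j)+(t-t_j)v^++y(t)$ for one such $v^+$. Here $y$ is $C^*$-Lipschitz and depends only on the inner relative variables.

Fix those variables and divide depth into intervals of length $\eps/V$. Nearness in the $l$-th interval confines $v^+$ to a ball of radius $C^*\eps/(t_0+l\eps/V)$. Summing the volumes of these balls gives (2).
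\end{proof}

\subsection{Finishing the proof}
A branch with irregular $X_j$ raises an \emph{alarm} at depth $t_j$. A regular branch raises an alarm at the first depth $t'$ with the following property. Some outside particle $i$, which has appeared by $t'$, is near a particle of the free evolution at a depth $t\le t'$, and one of these holds:
\begin{itemize}
\item (long) $t\ge t_j+h^2$;
\item (short) $j$ is real, $t_j\le t\le t_j+h^2$, $i$ is main, and both particles have appeared by $t$.
\end{itemize}
Before its alarm, a branch exerts no force on the outside and feels none. Indeed, such a force requires a contact between two particles of an old block, both of which have appeared. If $j$ is virtual, the branch does not enter an old block before $t_j+h^2$.

Every selected branch raises an alarm. Otherwise it is regular and follows its free evolution. Since $j$ is marked, either its family in a later layer touches another family, or $j$ is near another survivor at time $0$. By Lemma \ref{branch}(1), this contact is not inside the branch. So it causes a long alarm, a contradiction.

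For each regular branch choose one particle causing its alarm. If that particle belongs to another selected branch, draw an arrow to that branch. A graph with out-degrees at most one is $3$-colourable. We can therefore retain a set $\mathcal J$ of at least $\kappa m/\lambda$ branches with no arrows between them.

Now fix $\mathcal J$ and the set of its inner births, in at most $3^m$ ways. Condition $\mathbf P$ on all entries except the $X_j$, $j\in\mathcal J$. The parents determine which inner births belong to which branch, and the $X_j$ are independent.

Define a search as follows. Decode the diagram with the undiscovered branches removed; for real $j$ this includes removing $a_j$ at depth $t_j$. Nothing outside is attached to the removed parts. Let $\Omega_j(t)$ be the set of values of $X_j$ that would have raised an alarm by depth $t$, counting only particles outside all branches of $\mathcal J$. When $X_j$ is discovered, restore its branch. Stop the search if the decoding becomes undefined or some $|v_{a_j}(t_j)|$ exceeds $R$.

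Suppose the code is that of a diagram for which $\mathcal J$ was retained. A branch does not affect the outside before its alarm. By induction on the discoveries, the search reproduces the true trajectories of the outside particles that have appeared. So it discovers each $X_j$ exactly at its alarm.

We bound the measure of $\Omega_j$ at that moment. Irregular values contribute at most $\delta_2$. By Lemma \ref{branch}(2), long alarms contribute at most $C^*Vm(\eps/h^2)^{d-1}=o(1)$.

For a short alarm caused by $i$, let $Y$ be the space-time position of $i$ at depth $t_j$, or $Y=Y_i$ if $i$ appears later. The contact depth satisfies $|Y-Y_j|\le C^*(V(t-t_j)+\eps)$. By Lemma \ref{branch}(2), particle $i$ contributes at most $C^*V^d\chi(Y-Y_j)$. Since $j$ is not crowded and satisfies \eqref{late2}, the sum over $i$ is at most $C^*V^d\vartheta^{1/2}=o(1)$.

Thus every $X_j$ is discovered with $P_j(\Omega_j(T_j))\le2\delta_2$. By Lemma \ref{search}, the codes of our diagrams have probability at most $3^m(2\delta_2)^{\kappa m/\lambda}$. For small $\delta_2$ they are negligible, by \eqref{CS}. This proves Proposition \ref{propmaster}. \qed

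\section{Proof of the error term estimates}\label{sec.err}

\begin{proof}[Proof of Proposition \ref{properr}]
We return to physical time and use the fixed mesh. For $0\le i\le pL$, put $M_i=\mu^{2/3}V^{-4i}$ and $N_i=M_iV^2$. We prove by induction that
\begin{align}
\Big\|F(ih)-\sum_{m\le M_i}\Dc^F_m\Big\|_n&\le(C^*)^n2^{-M_i}&&(1\le n\le M_i),\label{T1}\\
\Pb(\xi_{ih}\text{ has a clump of size}>k)&\le C^*\mu\,2^{-k}&&(1\le k\le N_i).\label{T2}
\end{align}
The number of steps is bounded, so $C^*$ may grow at each step. Both statements hold for $i=0$. Assume them for $i-1$, and write $M=M_i$, $N=N_i$, $\xi=\xi_{(i-1)h}$ and $F=F((i-1)h)$.

\textbf{Proof part 1.} Applying $|\Ts_{h,k}|$ adds one step to a diagram without changing $m$. By \eqref{crude}, it multiplies the error in \eqref{T1} by at most $(C\mu)^k$, whereas $M_{i-1}=NV^2$. So Proposition \ref{propmaster} gives
\begin{equation}\label{T3}
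\big\||\Ts_{h,k}|F\big\|_n\le(C^*)^n2^{-n-k}\qquad(n\le M,\ n+k\le2N).
\end{equation}

Call a closed subset of $\xi$ \emph{linked} if it is a single cluster when it evolves by itself. The same argument, for open diagrams with one root, bounds the expected number of linked sets of size $k\le2N$ by $C^*\mu2^{-k}$.

A linked set is built from clumps by successive binary mergers of linked sets. So if there is one of size greater than $N$, there is either a clump of size greater than $N$ or a linked set of size in $(N,2N]$. With \eqref{T2} for $i-1$, this gives
\begin{equation}\label{T4}
\Pb(\text{some linked set has size}>k)\le C^*\mu\,2^{-k}\qquad(k\le N).
\end{equation}
Every clump at time $ih$ lies in a linked set, so \eqref{T2} follows.

\textbf{Proof part 2.} Let $\mathcal G$ be the event that no closed subset of $\xi$ of size greater than $N$ carries a heap with at most $M$ roots. Suppose there is such a heap, and all linked sets have size at most $N$. Remove its clusters one at a time, always from the last generation, together with any roots that they contain. We reach a heap of size in $(N,2N]$. By \eqref{T3} and \eqref{T4},
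\[
\Pb(\mathcal G^c)\le(C^*\mu)^M2^{-N}\le2^{-N/2}.
\]

Split the expectations defining $F$ and $F(ih)$ according to $\mathcal G$. On $\mathcal G$, the expansion of Lemma \ref{heap} contains only terms with $n+k\le N$. By \eqref{T3}, those with $k>M$ contribute at most $(C^*)^n2^{-M}$.

By \eqref{second}, the parts of $F$ and $F(ih)$ coming from $\mathcal G^c$ have norm at most $2^{n'}2^{-N/4}$ on $n'\le2M$ particles. Together with \eqref{crude}, this gives
\[
\Big\|F(ih)-\sum_{k\le M}\Ts_{h,k}F\Big\|_n\le(C^*)^n2^{-M}.
\]
Insert \eqref{T1} for $F$, and drop the diagrams with $m>M$ by Proposition \ref{propmaster}. This proves \eqref{T1} for $i$.

\textbf{Proof part 3.} Suppose $ih=\ell\tau$. Apply $(-g_\ell)*$ to \eqref{T1} and expand the factors $g_\ell$. By Lemma \ref{sum}(3) and Proposition \ref{propmaster}, the terms with more than $M$ particles in total contribute at most $(C^*)^n2^{-M}$. By Lemma \ref{cancel}, the others add up to $\sum_{m\le M}\Dc^E_m$. For $\ell=L$ this is the first claim of the proposition. For $\ell<L$, the identity $F(ih)=g_\ell*E_\ell$ restores \eqref{T1} with a new top layer of zero steps, and the induction continues.

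\textbf{Proof part 4.} If some $|v_j|$ reaches $V$ during step $i$, then its cluster is a linked set of energy at least $V^2/2$. By \eqref{T4} we may assume that its size is at most $N$. Count such sets by open diagrams as in part 1, using both Proposition \ref{propmaster} and Lemma \ref{sum}(1). Their expected number is at most
\[
C^*\mu\sum_m\min\big(2^{-m},\,C_\tau^me^{-\beta V^2/8}\big)+2^{-N}\le e^{-V^2/C^*}.
\]
Summing over the steps proves the second claim.
\end{proof}

\section{Proof of Proposition \ref{lower}}

Here we use the original dynamics \eqref{newton}.

\textbf{Proof part 1.} Let $\pi$ be the $f_0$-measure of the set of states excluded by $\xi_0$. By \eqref{void}, $\int f_s(t)\le\Eb(1-\pi)^s$. We have $\pi\le C\eps^d\Nc$, so $\Eb\pi^2\le C\eps^2$. Bonferroni's inequality, with $f_1(0)\ge(1-C\eps)f_0$ and $f_2(0)\le f_0^{\otimes2}$, gives $\Eb\pi\ge c\eps$. Use $(1-\pi)^s\le1-s\pi+s^2\pi^2/2$ for small $s\eps$, and monotonicity in $s$ otherwise. We obtain $1-\int f_s(t)\ge c\min(1,s\eps)$, which proves the first bound.

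\textbf{Proof part 2.} By part 1 we may assume $2\le s\le\mu$. By Lemma \ref{scatter}(2), there is a finite encounter whose incoming velocities differ from both outgoing ones. Let $U_1,U_2$ be small balls about the outgoing velocities. By continuity, for an open set of directions, every encounter ending in $U_1\times U_2$ starts with velocities outside $U_1\cup U_2$.

Take $f_0\in C_c^\infty$ supported in $\{v\in U_1\cup U_2\}$, and positive on $\{|x|\le2\}\times(U_1'\cup U_2')$ for smaller closed balls $U_j'$. The local solution of \eqref{boltz} satisfies $f(t)\ge c$ on $\{|x|\le1\}\times(U_1'\cup U_2')$ for small $t$.

Let $\mathcal A$ be the set of pairs with positions in the unit ball and velocities in $U_1'\times U_2'$ which, run backward by themselves, complete such an encounter within time $t$. Then $|\mathcal A|\asymp t/\mu$, and its sections have measure at most $Ct/\mu$. Put $s'=\min(s,\lfloor\mu^{1/2}\rfloor)$, and let $\mathcal B$ be the event that some pair among the first $s'$ particles lies in $\mathcal A$. The second moment method gives $\int_{\mathcal B}f(t)^{\otimes s}\ge c\,s'^2|\mathcal A|$.

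To bound the two-particle marginal of $f_s(t)$, sum over the union of the clusters of the two particles on $[0,t]$. If it has $2+k$ particles, the other $s-2$ labels contribute at most
\[
\mu^{2-s}\Eb(\Nc+k)_{s-2}\le(1+k/\mu)^s\le e^k .
\]
The term $k=0$ vanishes on $\mathcal A$. The other terms are bounded by open diagrams with one step. Lemma \ref{sum}(3), whose proof does not use the speed limit, bounds their sum by $C\sqrt t$. So $\int_{\mathcal B}f_s(t)\le C\sqrt t\,s'^2|\mathcal A|$. Fixing $t$ small proves the second bound. \qed

\appendix
\section{Some auxiliary results}

\begin{lemma}\label{flow}
Both dynamics are defined for all times from almost every configuration, and preserve Lebesgue measure and energy. Almost surely, pairs cross the distance $\eps$ transversally and one at a time.
\end{lemma}

\begin{proof}
Energy bounds the velocities and keeps particles away from a singular core. So a trajectory continues uniquely until it meets the set $\Sigma$ of tangential or simultaneous contacts, and up to that time the flow preserves measure. On compact sets, the $y$-neighbourhood of $\Sigma$ has measure $o(y)$. A trajectory that reaches $\Sigma$ lies in this neighbourhood at one of $O(1/y)$ fixed earlier times. Such trajectories form a null set.
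\end{proof}

The next lemma is a variant of \cite[Proposition A.1]{DHM}.

\begin{lemma}\label{envelope}
Under the hypotheses of Theorem \ref{main}, there is $\rho$ satisfying \eqref{rho}.
\end{lemma}

\begin{proof}
Let $a_k$ be the supremum of $e^{2\beta|v|^2}(f_0+|\nabla_xf_0|)$ over $|x-k|\le\sqrt d$, and take $\rho=c\sum_ka_ke^{-|x-k|}$. Let $D$ be either $f$, or $|f(t,x+y,v)-f(t,x,v)|/|y|$ with $0<|y|\le1$.

Along characteristics, $D(t)\le D(0)+\int_0^t\mathcal LD$. Here $\mathcal L$ is the positive linear operator obtained from the collision terms by replacing one factor by $Ce^{-2\beta|v|^2}$. For $\iota>0$ put
\[
w=(\rho+\iota)\exp\big(\Gamma t-\beta(2-t/\tf)|v|^2\big).
\]
Conservation of energy gives $\mathcal Lw\le C(1+|v|)w$. For large $\Gamma$,
\[
(\partial_t+v\cdot\nabla_x)w\ge(\Gamma+\beta|v|^2/\tf-|v|)\,w\ge2\mathcal Lw .
\]
So the finite number $\sup D/w$ is at most $C+\frac12\sup D/w$. Let $\iota\to0$.
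\end{proof}

In the last lemma, the flux argument for the duration, and the analyticity and convexity of $\Theta$, are as in \cite[Section 2]{OAI}. We use them to obtain a weighted bound and absolute continuity.

\begin{lemma}\label{scatter}
Normalize $\Phi$ as in Section \ref{param}, and give the incoming data $u\cdot\nu<0$ the measure $|u\cdot\nu|\,du\,d\nu$.
\begin{enumerate}
\item The duration $\theta$ satisfies $\int_{|u|\le2V}\theta\,(1+|u|^{-1})\,|u\cdot\nu|\,du\,d\nu\le C\eps V^d$.
\item In the frame where one particle is initially at rest, each of the two outgoing velocities has an absolutely continuous distribution on $\Rb^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
In microscopic units, the relative motion conserves $|\dot y|^2+4\Phi(y)=|u|^2$. By Liouville's theorem, the integral of $\theta/\eps$ over $|u|\le R$ is the phase volume swept out during the encounters. It is at most the volume of $\{|y|\le1,\ 0\le|\dot y|^2+4\Phi(y)\le R^2\}$. Since $\Phi$ is bounded below, this is at most $CR^2(1+R)^{d-2}$. Summing over dyadic $R$ gives (1).

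For (2), let $\ell$ be the angular momentum and $r_*\in(0,1)$ the least distance. Put $\lambda=4/\ell^2$, so that $|u|^2=4\Phi(r_*)+4/(\lambda r_*^2)$. By Sard's theorem, the turning point is simple for almost all data. The angle between the asymptote and the apse line is
\[
\Theta=\int_{r_*}^\infty\frac{(1+\lambda q(r))^{-1/2}\,dr}{r^2\sqrt{r_*^{-2}-r^{-2}}},\qquad q(r)=\frac{\Phi(r_*)-\Phi(r)}{r_*^{-2}-r^{-2}} .
\]
The two outgoing speeds are $|u||\cos\Theta|$ and $|u||\sin\Theta|$.

Fix $r_*$. The function $q$ is bounded, and by the normalization it is not identically zero. The values of $\lambda$ with a simple turning point at $r_*$ form the interval $\{\lambda>0:\inf(1+\lambda q)>0\}$. There $\Theta$ is analytic and strictly convex, and $\Theta=\pi/2+O(\lambda)$. As $\lambda\to0$, the function $|u|^2\cos^2\Theta$ tends to $0$ without vanishing identically, and $|u|^2\sin^2\Theta$ tends to infinity. Both are therefore nonconstant analytic functions of $\lambda$, so their preimages of null sets are null.

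By Fubini's theorem the same holds in the variables $(r_*,\lambda)$. The map from these to $(|u|^2,\ell)$ is $C^1$, so it sends null sets to null sets. Hence both speeds have absolutely continuous distributions. Given the speed, the direction is uniform by rotation invariance.
\end{proof}

\end{document}
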